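\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thm2}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{kor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\wind}{wind}

\begin{document}

\title[Almost commuting self-adjoint matrices]{Almost commuting self-adjoint matrices --- an algorithm for two, hardness for five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a deterministic polynomial-time algorithm that takes two self-adjoint matrices and returns a commuting pair whose distance from them, in operator norm, is within a universal factor of the least possible. Real input gives real output, and self-dual input gives self-dual output. At its core is a short constructive proof of Lin's theorem with the optimal square-root estimate. We also find that the distance from a matrix to the normal matrices is, up to universal factors, determined by a semidefinite program.

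For five matrices there is no such algorithm unless $\mathrm{P}=\mathrm{NP}$. We prove that it is NP-hard to approximate the distance to commuting tuples within any constant factor, even for tuples that almost commute. The same holds for eight real or self-dual matrices.
\end{abstract}

\maketitle

\section{Introduction}

Lin's theorem \cite{Lin} says that a small commutator between two self-adjoint matrices can be removed by a small perturbation, whatever the size of the matrices. All norms below are operator norms.

\begin{thm} {\rm(Lin)}
Given $\e>0$ there is a $\delta>0$ with the following property. If $A,B$ are self-adjoint contractions in any $M_n(\C)$ and $\|[A,B]\|<\delta$, then there are commuting self-adjoint $A',B'$ with $\|A-A'\|,\|B-B'\|<\e$.
\end{thm}

Friis and R{\o}rdam \cite{FR} found a short proof. Loring and S{\o}rensen \cite{LS} extended the theorem to real and to self-dual matrices, and Herrera \cite{Herrera} to the remaining symmetry classes of the ten-fold way. After quantitative work of Hastings \cite{Hastings}, Kachkovskiy and Safarov \cite{KS} proved that one can take $\e=C\delta^{1/2}$, with no bound on $\|A\|$ or $\|B\|$. Scaling shows that this exponent is optimal.

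In applications one wants to find $A'$ and $B'$, since their joint eigenvectors serve as Wannier functions. Loring and S{\o}rensen therefore asked in \cite{LS} for an algorithm. The usual method of joint diagonalization \cite{CS} works with the Frobenius norm. Recent work treats the normalized Hilbert--Schmidt norm \cite{BK} and local Hamiltonians \cite{FNP}. The proof in \cite{KS} is largely made of explicit operations, but we know of no analysis of it as an algorithm.

There is also a sharper question. For a tuple $X=(X_1,\dots,X_d)$ of self-adjoint matrices put
\[
\dist(X)=\min\Bigl\{\max_r\|X_r-X_r'\| \Bigm| X_1',\dots,X_d' \text{ self-adjoint and commuting}\Bigr\}.
\]
The commutator does not determine the order of magnitude of this distance. For example, $\left(\begin{smallmatrix}0&0\\0&M\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ have a commutator of norm $M$ and are within $1$ of a commuting pair. So we should ask for a commuting pair that is nearly the best one for the given input. Up to a factor of two, this is the old problem of the nearest normal matrix \cite{Higham}.

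For three or more matrices Lin's theorem fails \cite{Davidson}. The failure is often detected by a $K$-theoretic index that can be computed quickly \cite{HL,Loring}. One might hope that a long enough list of such indices would always tell us whether a tuple is close to a commuting one.

We solve the first two problems, and show that for five matrices the last hope is incompatible with standard assumptions of complexity theory. We work in one of three classes: complex, real or self-dual. A matrix in the chosen class is called \emph{structured}. We write $\dist_\tau(X)$ for the distance to structured commuting tuples.

\begin{thm2}\label{thmAlg}
There are a constant $C$ and an algorithm which, given structured self-adjoint $A,B$ and $\delta>0$ with $\|[A,B]\|\le\delta$, returns commuting structured self-adjoint $A',B'$ with
\[
\|A-A'\|,\ \|B-B'\|\le C\delta^{1/2}.
\]
Apart from a bounded number of matrix products, the algorithm consists of five diagonalizations and one polar decomposition. On rational input it can be run in deterministic polynomial time, with rational output that commutes exactly.
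\end{thm2}

Let $\mu(A,B)$ be the infimum of all $t\ge0$ for which there are finitely many points $(\alpha_i,\beta_i)\in\R^2$ and matrices $E_i\geq 0$ with $\sum_iE_i=1$ and
\begin{equation}\label{eqSDP}
\sum_i(A-\alpha_i)E_i(A-\alpha_i)\le t^2,\qquad \sum_i(B-\beta_i)E_i(B-\beta_i)\le t^2 .
\end{equation}
This is the least worst-case error of a joint measurement of $A$ and $B$, with error measured as in \cite{Ozawa}. Once the points are fixed, minimizing $t^2$ is a semidefinite program.

\begin{thm2}\label{thmOpt}
There is a constant $C$ such that all structured self-adjoint $A,B$ satisfy
\[
\mu(A,B)\le\dist(A,B)\le\dist_\tau(A,B)\le C\mu(A,B).
\]
There is a deterministic polynomial-time algorithm which, given rational $A,B$, returns a commuting structured self-adjoint pair within $C\dist(A,B)$ of $(A,B)$.
\end{thm2}

\begin{thm2}\label{thmHard}
There are constants $c,C>0$ such that for every fixed $\delta>0$ the following promise problem is NP-hard. Given five self-adjoint matrices over $\Q(i)$ with $\|[X_r,X_s]\|\le\delta$ for all $r,s$, decide whether
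\[
\dist(X)\le C\delta^{1/2}\qquad\text{or}\qquad \dist(X)\ge c.
\]
Hence for each $d\ge5$ it is NP-hard to approximate $\dist$ on $d$-tuples within any constant factor. For each $d\ge 8$ the same is true of $\dist_\tau$ on real and on self-dual $d$-tuples.
\end{thm2}

The norms of the $X_r$ in Theorem~\ref{thmHard} grow with the instance. This does not affect the conclusion about approximation, which is invariant under scaling. The theorem also limits what indices can do. Unless $\mathrm{NP}=\mathrm{coNP}$, there is no type of obstruction that has a short description, can be checked in polynomial time, is present whenever $\dist(X)\ge c$, and rules out $\dist(X)\le C\delta^{1/2}$.

Several ideas in the proofs are borrowed. Opening a hole in the spectrum by a unitary polar factor comes from \cite{FR,KS}, and its structured form from \cite{LS}. Reducing Lin's theorem to the construction of almost invariant spectral cuts goes back to Davidson \cite{Davidson} and was used by Hastings \cite{Hastings}. The hardness proof uses Berg's gradual exchange \cite{Berg}, the winding number of Exel and Loring \cite{EL}, and a reduction from Label Cover in the manner of \cite{ABSS,Dinur}. Hardness of an exact optimal filling problem is due to Dunfield and Hirani \cite{DH}. The new point in Theorem~\ref{thmHard} is that a nearby commuting tuple encodes an \emph{integral} filling of a cycle, with coefficients bounded by local dimensions.

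Two things are left undone. We do not compute the constants, and we do not determine the complexity for three or four matrices.

\section{Structured matrices}

\subsection{The three classes}

In the real class let $\tau$ be the transpose. In the self-dual class let $\tau$ be the dual operation
\[
\begin{pmatrix}A_{11}&A_{12}\\A_{21}&A_{22}\end{pmatrix}^{\sharp}
=\begin{pmatrix}A_{22}^T&-A_{12}^T\\-A_{21}^T&A_{11}^T\end{pmatrix}.
\]
In both cases $\tau$ is linear, has order two, commutes with the adjoint and reverses products. A matrix $X$ is structured if $X^\tau=X$. In the complex class every matrix is structured. Thus the structured self-adjoint matrices are the self-adjoint matrices over $\F=\R$, $\H$ or $\C$, respectively.

A function of a structured normal matrix is structured. So is $XYX$ when $X$ and $Y$ are, and so is $XY$ if they also commute. We need one more fact, from \cite{LS}.

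\begin{lemma}\label{lemPolar}
The unitary polar factor of an invertible structured matrix is structured.
\end{lemma}
\begin{proof}
If $U=z(z^*z)^{-1/2}$ and $z^\tau=z$, then $U^\tau=(zz^*)^{-1/2}z=U$.
\end{proof}

\subsection{Windows}

Throughout, $C$ denotes an absolute constant that may change from line to line. We use the following standard estimate \cite{AP}. If $X$ is self-adjoint and $p\in C^2(\R)$, with $p$ and $p''$ bounded, then
\begin{equation}\label{eqOL}
\|[p(X),Y]\|\le C\bigl(\|p\|_\infty+\|p''\|_\infty\bigr)\|[X,Y]\|.
\end{equation}

Let $(P_k)$ be mutually orthogonal projections with sum $1$. The \emph{pinching} of $Y$ by this family is $\sum_kP_kYP_k$. It equals the average of $D_\sigma YD_\sigma$ over all choices of signs $\sigma_k=\pm1$, where $D_\sigma=\sum_k\sigma_kP_k$.

The \emph{windows} of a self-adjoint matrix $X$ are its spectral projections $W_k$ for the intervals $[6k-3,6k+3)$, $k\in\Z$. Put $s(t)=t-6k$ on the $k$th interval. Fix piecewise polynomial $C^2$ functions, with rational coefficients and breakpoints,
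\[
h_0\colon\R\to[-1,1],\qquad \varphi_0\colon\R\to[0,1].
\]
We require that $h_0(t)=\pm1$ for $\pm t\ge1$, that $\varphi_0=1$ on $[-1,1]$, and that $\varphi_0=0$ outside $[-2,2]$. Define
\[
h=h_0\circ s,\qquad \varphi=\varphi_0\circ s,\qquad \psi=1-\varphi,\qquad g(t)=t-s(t)+3h(t).
\]
Then $\varphi$ and $g(t)-t$ are periodic and $C^2$. The function $g$ equals $6k+3$ on $[6k+1,6k+5]$. Note that $h^2=1$ on the support of $\psi$. We set $\sgn(0)=1$.

\begin{lemma}\label{lemWindows}
Let $X,Y$ be self-adjoint with $\|[X,Y]\|\le\e$, and let $Y_0$ be the pinching of $Y$ by the windows of $X$. Then
\[
\|[h(X),Y_0]\|\le C\e,\qquad \|(Y-Y_0)\varphi(X)\|\le C\e .
\]
Also $\|[p(X),Y_0]\|\le\|[p(X),Y]\|$ for every function $p$.
\end{lemma}
\begin{proof}
The $k$th block of $[h(X),Y_0]$ is $W_k[h_0(X-6k),Y]W_k$, so the first estimate follows from \eqref{eqOL}. For the second, let $D_\sigma=\sum\sigma_kW_k$. Since $\varphi$ vanishes near the ends of the intervals, $D_\sigma\varphi(X)$ is a function of $X$ to which \eqref{eqOL} applies uniformly in $\sigma$. Now average the identity
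\[
(Y-D_\sigma YD_\sigma)\varphi(X)=[Y,\varphi(X)]-D_\sigma[Y,D_\sigma\varphi(X)].
\]
The last claim holds because $[p(X),Y_0]$ is the pinching of $[p(X),Y]$.
\end{proof}

\section{An algorithm for Lin's theorem}

\subsection{Cutting the spectrum}

The map
\[
\rho(w)=w/\max(|\operatorname{Re}w|,|\operatorname{Im}w|)
\]
sends the unit circle onto the boundary of the square $[-1,1]^2$. We use it to replace an almost commuting pair of contractions by a commuting pair that agrees with it along that boundary.

\begin{lemma}\label{lemSquare}
For each $\eta>0$ there is an $\e>0$ for which the following holds in all $M_n(\C)$. Let $a,b$ be self-adjoint contractions, let $z=a+ib$, and let $U$ be a unitary, with
\[
\|[a,b]\|\le\e,\qquad \bigl\|z-U|z|\bigr\|\le\e.
\]
Write $\rho(U)=F+iG$ with $F,G$ self-adjoint. If $y$ is a contraction with $\|(1-a^2)y\|\le\e$ or $\|(1-b^2)y\|\le\e$, then
\[
\|(F-a)y\|,\ \|(G-b)y\|\le\eta.
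\]
\end{lemma}
\begin{proof}
Otherwise take a sequence of counterexamples with $\e\to0$. By passing to a subsequence, and by symmetry, assume $\|(1-a^2)y\|\to0$. Work in $\prod M_{n_j}/\bigoplus M_{n_j}$. There $z$ is normal, $z=U|z|$ and $(1-a^2)y=0$.

Since $U|z|^2U^*=zz^*=|z|^2$, the elements $U$ and $|z|$ generate a commutative $C^*$-algebra. It contains $a$, $b$, $F$ and $G$. At a character where $a^2=1$ we have $U=z/|z|$ and $\rho(U)=z$. So $F-a$ and $G-b$ lie in the closed ideal of this algebra generated by $1-a^2$. They therefore annihilate $y$, a contradiction.
\end{proof}

The next result is the main step. It replaces $f$ by a self-adjoint unitary, and controls the commutator with $Y$ without any bound on $\|Y\|$.

\begin{prop}\label{propCut}
For each $\eta>0$ there is an $\e>0$ for which the following holds. Let $f,Y$ be structured and self-adjoint, with $\|f\|\le1$ and $\|[f,Y]\|\le\e$. Let $Q$ be the spectral projection of $f$ for $\{-1,1\}$. Then the procedure below yields a structured self-adjoint unitary $S\in C^*(1,f,Y)$ with
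\[
\|[S,Y]\|\le12,\qquad \|(S-f)Q\|\le\eta.
\]
\end{prop}

The procedure has four steps.
\begin{enumerate}[(1)]
\item Diagonalize $Y$, and let $W_j$ be its windows. Put $a=\sum_jW_jfW_j$ and $b=h(Y)$.
\item Add a scalar of modulus at most $\e$ to $a+ib$ to make it invertible. All but finitely many scalars will do. Let $U$ be the unitary polar factor.
\item Diagonalize $U$. Write $\rho(U)=F+iG$, and put $E=\sgn G$ and
\[
\Pi_j=\tfrac12(1+E)W_j+\tfrac12(1-E)W_{j+1}.
\]
\item Put $\hat f=f-a+F$ and $\hat f_0=\sum_j\Pi_j\hat f\Pi_j$. Diagonalize $\hat f_0$ and return $S=\sgn\hat f_0$.
\end{enumerate}

\begin{proof}
The matrix $U$ commutes with the $W_j$, and it is structured by Lemma~\ref{lemPolar}. So the $\Pi_j$ are mutually orthogonal structured projections with sum $1$, and they commute with $F$. It follows that $S$ is structured and commutes with
\[
\hat Y=\sum_j(6j+3)\Pi_j=Y-s(Y)+3E.
\]
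As $\|Y-\hat Y\|\le6$, we have $\|[S,Y]\|\le12$.

Write $x\approx x'$ if $\|x-x'\|$ is bounded by a universal function of $\e$ that tends to $0$ with $\e$. Abbreviate $\varphi(Y)$ and $\psi(Y)$ to $\varphi$ and $\psi$. By Lemma~\ref{lemWindows},
\begin{equation}\label{eqOff}
[a,b]\approx0,\qquad \psi(f-a)\approx f-a\approx(f-a)\psi .
\end{equation}
Also $a+ib\approx U|a+ib|$, so Lemma~\ref{lemSquare} is available. We will use the scalar inequalities
\begin{equation}\label{eqSign}
|\sgn t\mp1|\le2|t\mp1|.
\end{equation}

We first show that $\hat f_0\approx\hat f$. Put $E^0=\sgn s(Y)$ and $\psi_\pm=\frac12(1\pm E^0)\psi$. Then $b\psi_\pm=\pm\psi_\pm$, so Lemma~\ref{lemSquare} gives $G\psi_\pm\approx\pm\psi_\pm$. By \eqref{eqSign} the same holds with $E$ in place of $G$. Hence $(E-E^0)\psi\approx0$.

For signs $\sigma_j$, let $D_\sigma=\sum\sigma_j\Pi_j$. Let $D^0_\sigma$ be defined in the same way with $E^0$ in place of $E$. Then
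\[
D_\sigma-D_\sigma^0=\sum_j\tfrac12(\sigma_j-\sigma_{j-1})W_j(E-E^0),
\]
so $D_\sigma\psi\approx D_\sigma^0\psi$, uniformly in $\sigma$. Now $D^0_\sigma$ is the function of $Y$ that equals $\sigma_j$ on $[6j,6j+6)$, and $\psi$ vanishes near its jumps. By \eqref{eqOL} and Lemma~\ref{lemWindows}, $D^0_\sigma\psi$ almost commutes with $f$ and with $a$, uniformly in $\sigma$. With \eqref{eqOff} we get
\[
D_\sigma(f-a)\approx D^0_\sigma\psi(f-a)\approx(f-a)\psi D^0_\sigma\approx(f-a)D_\sigma.
\]
Since $D_\sigma$ commutes with $F$, it almost commutes with $\hat f$. Averaging over $\sigma$ gives $\hat f_0\approx\hat f$.

Next we show that $\hat fQ\approx fQ$, that is, $(F-a)Q\approx0$. We have $(1-b^2)\psi Q=0$. We also have $a\varphi\approx f\varphi\approx\varphi f$, and so
\[
(1-a^2)\varphi Q\approx\varphi(1-f^2)Q=0.
\]
Apply Lemma~\ref{lemSquare} to $y=\psi Q$ and to $y=\varphi Q$, and add.

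Let $Q_\pm$ be the spectral projections of $f$ at $\pm1$. We have shown that $\hat f_0Q_\pm\approx\pm Q_\pm$. By \eqref{eqSign}, $SQ_\pm\approx\pm Q_\pm$, as required.
\end{proof}

\subsection{The proof of Theorem \ref{thmAlg}}

After scaling, it suffices to treat $\|[A,B]\|\le\delta_0$, where $\delta_0\le 1$ is a small absolute constant, and to find a commuting pair within distance $C$. The algorithm is as follows.
\begin{enumerate}[(i)]
\item Diagonalize $A$. Put $f=h(A)$, and let $B_0$ be the pinching of $B$ by the windows of $A$.
\item Apply Proposition~\ref{propCut}, with $\eta=1/6$, to $f$ and $Y=B_0$. Call the result $S$.
\item Diagonalize $\hat A=g(A)+3\varphi(A)(S-f)\varphi(A)$, and put $A'=g(\hat A)$.
\item Let $B'$ be the pinching of $B$ by the eigenprojections of $A'$.
\end{enumerate}
By Lemma~\ref{lemWindows} we can fix $\delta_0$ so that step (ii) is legitimate. The output is structured and commutes. It remains to estimate the errors.

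Since $f$ and $B_0$ commute with the windows of $A$, so does $S$. Thus
\[
g(A)+3(S-f)=A-s(A)+3S
\]
has spectrum in $6\Z+3$, and it is within $6$ of $A$. We have $\psi(A)=Q\psi(A)$, so $\|(S-f)\psi(A)\|\le1/6$. It follows that $\hat A$ is within $1$ of this matrix. Therefore $A'$ has spectrum in $6\Z+3$, and $\|A-A'\|\le8$.

By \eqref{eqOL}, the commutators of $B$ with $g(A)$ and with $(\varphi^2h)(A)$ have norm at most $C$. Writing $\varphi$ for $\varphi(A)$, Lemma~\ref{lemWindows} gives
\[
\|[\varphi S\varphi,B]\|\le\|[S,B_0]\|+2\|[\varphi,B_0]\|+2\|(B-B_0)\varphi\|\le C.
\]
So $\|[\hat A,B]\|\le C$, and $\|[A',B]\|\le C$ by \eqref{eqOL} again. The eigenvalues of $A'$ differ by multiples of $6$, and hence
\[
B'=\frac3\pi\int_0^{\pi/3}e^{itA'}Be^{-itA'}\,dt.
\]
This gives $\|B-B'\|\le\frac\pi6\|[A',B]\|\le C$. We have proved Theorem~\ref{thmAlg}, except for its last sentence.

\subsection{Rational arithmetic}

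Running times are measured in terms of the bit length of the input. The following is a form of Jacobi's method.

\begin{lemma}\label{lemJacobi}
Given a rational self-adjoint matrix $H$ over $\F$ and a rational $\theta>0$, one can compute in polynomial time a rational unitary $V$ over $\F$ and a rational real diagonal $\Lambda$ with $\|H-V\Lambda V^*\|\le\theta$.
\end{lemma}
\begin{proof}
We may assume $\theta<\|H\|$. While some off-diagonal entry has modulus above $\theta/n$, take the largest one. Conjugate by a $2\times2$ unitary that at least halves its modulus. A diagonal phase followed by a plane rotation would remove the entry exactly. By stereographic projection both can be approximated well enough by exact rational unitaries with $O(\log(n\|H\|/\theta))$ bits.

Each step multiplies the sum of the squared moduli of the off-diagonal entries by at most $1-n^{-2}$. So there are $O(n^2\log(n\|H\|/\theta))$ steps, and the product of the unitaries has polynomial bit length. Let $\Lambda$ be the final diagonal.
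\end{proof}

Scale $A$ and $B$ by a rational factor so that $\|[A,B]\|\le\delta_0/2$. Choose $\theta$ so that $\theta(1+\|B\|)$ is a small fixed multiple of $\delta_0$. Whenever the algorithm diagonalizes $A$, $B_0$, $\hat f_0$ or $\hat A$, first replace that matrix by the approximation from Lemma~\ref{lemJacobi}. Do this within the blocks already constructed. Then every exact commutation used above remains exact, and each estimate changes by $O(\theta(1+\|B\|))$.

For $U$ we also work block by block. One of any $n+1$ distinct small rational scalars makes $a+ib$ invertible. The resulting rational matrix $z$ has an inverse of norm at most $2^{\mathrm{poly}}$. So Lemma~\ref{lemJacobi}, applied to $z^*z$ over $\C$, lets us compute the polar factor to any polynomial number of bits. Try polynomially many rational points $\zeta$ on the circle, to find one for which $\|(1+\zeta U)^{-1}\|$ is polynomially bounded. The Cayley transform $i(1-\zeta U)(1+\zeta U)^{-1}$ is self-adjoint over $\F$. Approximate it by a rational self-adjoint matrix over $\F$, apply Lemma~\ref{lemJacobi}, and transform back. We obtain a structured rational unitary within $\theta$ of $U$, together with a rational diagonalization. This is enough for Lemma~\ref{lemSquare}.

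All functions used in the algorithm take rational values at rational points. There are boundedly many stages, so bit lengths stay polynomial. This finishes the proof of Theorem~\ref{thmAlg}. \qed

\section{The nearest commuting pair}

The following lemma turns a joint measurement into an input for Theorem~\ref{thmAlg}.

\begin{lemma}\label{lemPOVM}
If \eqref{eqSDP} holds, then $A_1=\sum\alpha_iE_i$ and $B_1=\sum\beta_iE_i$ satisfy
\[
\|A-A_1\|,\ \|B-B_1\|\le t,\qquad \|[A_1,B_1]\|\le2t^2.
\]
\end{lemma}
\begin{proof}
Define an isometry $V\colon\C^n\to\bigoplus_i\C^n$ by $V\xi=(E_i^{1/2}\xi)_i$. Let $M=\bigoplus\alpha_i$ and $N=\bigoplus\beta_i$. Then \eqref{eqSDP} says that $\|MV-VA\|\le t$ and $\|NV-VB\|\le t$. Since $A_1=V^*MV$ and $B_1=V^*NV$, the first claim follows.

With $P=1-VV^*$ we have $\|PMV\|,\|PNV\|\le t$. As $M$ and $N$ commute,
\[
[A_1,B_1]=V^*NPMV-V^*MPNV.\qedhere
\]
\end{proof}

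\begin{proof}[Proof of Theorem \ref{thmOpt}]
Let $A',B'$ be a commuting self-adjoint pair with joint eigenprojections $E_i$ and joint eigenvalues $(\alpha_i,\beta_i)$. The two sums in \eqref{eqSDP} are then $(A-A')^2$ and $(B-B')^2$. So $\mu\le\dist$.

If $A$ and $B$ are structured, then \eqref{eqSDP} is preserved when $E_i$ is replaced by $(E_i+E_i^\tau)/2$. So we may take $A_1$ and $B_1$ structured. Lemma~\ref{lemPOVM} and Theorem~\ref{thmAlg} give $\dist_\tau\le C\mu$.

For the algorithm, assume $[A,B]\ne0$. Put $\Delta=\dist(A,B)$ and $m=\max(\|A\|,\|B\|)$. Then $\Delta\le m$, and so $\|[A,B]\|\le6m\Delta$. Hence we can compute a rational $r$ with $0<r\le\Delta$. Apply Lemma~\ref{lemJacobi} with tolerance $r$ to $A$ and to $B$. Let $\Gamma\subset\Q^2$ be the product of the two lists of eigenvalues. It has at most $n^2$ points.

Each joint eigenvalue of a nearest commuting pair is within $\Delta+r$ of a point of $\Gamma$, in each coordinate. Moving it there gives a commuting pair within $3\Delta$ of $(A,B)$. So the semidefinite program \eqref{eqSDP}, with the points of $\Gamma$ and structured $E_i$, has optimal value $t^2\le9\Delta^2$.

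The set of admissible families $(E_i)$ is bounded. In its affine hull it contains a ball of known radius about $E_i=1/|\Gamma|$. So the ellipsoid method \cite{GLS} minimizes the larger of the two norms in \eqref{eqSDP}, to any polynomial number of bits, in polynomial time. Mixing its output with a small multiple of the central family makes it exactly admissible. We obtain rational $E_i$ and a rational bound $t^2\le10\Delta^2$. Now apply Theorem~\ref{thmAlg} to $A_1,B_1$ with $\delta=2t^2$.
\end{proof}

\begin{kor}
For every $T=A+iB\in M_n(\C)$, with $A,B$ self-adjoint, the distance from $T$ to the normal matrices lies between $\mu(A,B)$ and $C\mu(A,B)$. For rational $T$, a normal matrix that is nearest up to a universal factor can be found in polynomial time.
\end{kor}

\section{Walks on square complexes}

\subsection{Walks and their matrices}

Let $K$ be the $2$-skeleton of the tiling of $\R^4$ by unit cubes. We orient its edges and squares by the order of the coordinates. All chains have integer coefficients.

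\begin{Def}
A \emph{walk with step $\eta$} consists of a finite set $\Omega$, a permutation $u$ of $\Omega$, and a map $y\colon\Omega\to K$ with $0\le y_4\le1$. We require, for each $\omega$, that either $y(u\omega)=y(\omega)$, or these two points lie on a common closed edge at distance at most $\eta$.

The \emph{flow} of the walk is the $1$-cycle whose coefficient at an edge is the total signed displacement along that edge. For a square $Q$, let $n_Q$ be the number of $\omega$ with $y(\omega)$ in the interior of $Q$.
\end{Def}

On $\ell^2(\Omega)$ we regard $u$ as a unitary, and $y_1,\dots,y_4$ as diagonal matrices. We define five self-adjoint matrices $X(u,y)$ by
\[
X_r=y_r\quad(r=1,2,3),\qquad X_4+iX_5=\tfrac12\bigl((1+y_4)u+u(1+y_4)\bigr).
\]
Their commutators have norm at most $C\eta$. Suppose $u'$ is unitary, the $y_r'$ are self-adjoint with $0\le y_4'\le1$, and all five commute. Then the same formulas give a commuting tuple, and
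\begin{equation}\label{eqTransfer}
\dist X(u,y)\le3\max\bigl(\|u-u'\|,\max_r\|y_r-y_r'\|\bigr).
\end{equation}

We will show that $X(u,y)$ is near a commuting tuple roughly when the flow bounds a $2$-chain whose coefficients are controlled by the numbers $n_Q$.

\subsection{From fillings to commuting matrices}

\begin{prop}\label{propYes}
Let $\mathcal Y$ be a finite set of squares in $K\cap\{0\le y_4\le1\}$, with positive integer capacities $m_Q$. Let $\beta$ be the sum of a given list of closed edge paths in the same region, and let $L\geq 2$ be an integer. One can construct a walk with step $L^{-2}$ and flow $\beta$ such that:
\begin{enumerate}[(i)]
\item $n_Q=4m_QL^3$ for $Q\in\mathcal Y$, and $n_Q=0$ otherwise;
\item if $\beta=\partial x$ for a $2$-chain $x$ supported in $\mathcal Y$ with $|x_Q|\le m_Q$, then $\dist X(u,y)\le C/L$.
\end{enumerate}
The construction takes time polynomial in $L$, $\sum m_Q$ and the size of the data.
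\end{prop}
\begin{proof}
We first define a set $V$, a permutation $\sigma$ of $V$ and a map $p\colon V\to K$. Divide each $Q\in\mathcal Y$ into $L^2$ small squares. For each small square take $m_Q$ cycles of length four, with $p$ equal to its center. For each closed path take one cycle, along which $p$ runs in order through the points of $L^{-1}\Z^4$ on that path.

Let $\Omega=V\times\{0,\dots,L-1\}$. For a permutation $\kappa$ of $V$ put
\[
u_\kappa(\alpha,t)=(\alpha,t+1)\quad(t<L-1),\qquad u_\kappa(\alpha,L-1)=(\kappa\alpha,0).
\]
Our walk is $u=u_\sigma$, with
\[
y(\alpha,t)=(1-t/L)\,p(\alpha)+(t/L)\,p(\sigma\alpha).
\]
It has the stated step and flow, and it satisfies (i).

Suppose $x$ is as in (ii). In each small square of $Q$, take $|x_Q|$ of the four-cycles. Move their points to the four corners of the small square, running around it in the direction of $-x_Q\,\partial Q$. Call the new map $\tilde p$. The matrices $\tilde y(\alpha,t)=\tilde p(\alpha)$ are within $1/L$ of $y$.

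The arrows $\tilde p(\alpha)\to\tilde p(\sigma\alpha)$ are either trivial or edges of the fine lattice, and they add up to $\beta-\partial x=0$. So each fine edge occurs equally often in both directions. Pairing opposite arrows, we get an involution $\iota$ of $V$ with $\tilde p(\iota\alpha)=\tilde p(\sigma\alpha)$ for all $\alpha$. Then $\iota\sigma^{-1}$ preserves $\tilde p$. Write $\iota\sigma^{-1}=e^{iT}$ on $\ell^2(V)$, where $T$ is self-adjoint, commutes with $\tilde p$, and has $\|T\|\le\pi$.

We now make Berg's exchange. Let $W$ act as $e^{i(1-t/L)T}$ on the layer $\ell^2(V\times\{t\})$. Then $W$ commutes with $\tilde y$. Comparing consecutive layers gives
\[
Wu_\sigma W^*=u_\iota\,(e^{-iT/L}\otimes1).
\]
The unitary $u_\iota$ commutes with $\hat y(\alpha,t)=\frac12(\tilde p(\alpha)+\tilde p(\iota\alpha))$, and $\hat y$ is within $1/L$ of $\tilde y$. So $(W^*u_\iota W,W^*\hat yW)$ is a commuting family within $\pi/L$ of $(u,y)$. Apply \eqref{eqTransfer}.
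\end{proof}

\subsection{From commuting matrices to fillings}

Let $u$ be a unitary on $\C^n$, and let $v$ be close to a unitary and almost commute with $u$. As in \cite{EL}, let $\wind(u,v)$ be the winding number about $0$ of the closed curve
\[
t\mapsto\det\bigl((1-t)uv+tvu\bigr),\qquad 0\le t\le1.
\]
It is unchanged by small perturbations and by simultaneous unitary conjugation. It is additive over direct sums, and it vanishes on commuting pairs. Passing from $uvv'$ to $vv'u$ by way of $vuv'$ shows that
\[
\wind(u,vv')=\wind(u,v)+\wind(u,v').
\]
In particular, $\wind(u,v^*)=-\wind(u,v)$. The curve is a polynomial in $t$ of degree at most $n$, and each linear factor changes argument by less than $\pi$. So $|\wind(u,v)|\le n/2$.

\begin{prop}\label{propNo}
There is an absolute constant $c>0$ with the following property. Suppose a walk has step at most $c$ and flow $\beta$, and that $\dist X(u,y)\le c$. Then $\beta=\partial x$ for a $2$-chain $x$ with $|x_Q|\le n_Q/2$ for every square $Q$.
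\end{prop}
\begin{proof}
Here $\approx$ denotes an error bounded by a universal function of $c$ that tends to $0$ with $c$.

Let $X'$ be a commuting tuple within $c$ of $X(u,y)$. The normal matrix $Z'=X_4'+iX_5'$ satisfies $Z'\approx u(1+y_4)$, so it is invertible. Put
\[
u'=Z'|Z'|^{-1},\qquad y_4'=|Z'|-1,\qquad y_r'=X_r'\quad(r\le3).
\]
These commute, and $(u',y')\approx(u,y)$. A joint eigenvector of $y'$ is an approximate joint eigenvector of $y$, so each joint eigenvalue of $y'$ is close to $K$. After moving these eigenvalues we may assume that they lie in $K$.

If $F\colon K\to\C$ is continuous and constant outside a bounded set, then $F(y)\approx F(y')$. To see this, approximate $F$ uniformly by a constant plus the restriction of a Schwartz function. Then use the Fourier transform and
\[
\|e^{i\xi\cdot y}-e^{i\xi\cdot y'}\|\le\sum_r|\xi_r|\,\|y_r-y_r'\|.
\]
The bound depends only on $F$ up to translation. We will use finitely many functions up to translation, so our estimates are uniform.

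For a square $Q$, let $\theta_Q\colon K\to\{|w|=1\}$ be the angular function about the center of $Q$ on the interior of $Q$. Set it equal to $1$ at the center and everywhere else. Let $Q^\circ$ be the concentric square of half the size. Choose a continuous $\chi_Q\colon K\to[0,1]$ that is supported in $Q^\circ$ and equals $1$ near the center.

For an edge $e$ we define a unimodular function $F_e$ on $K$. Along $e$, parametrized by $t\in[0,1]$, it is $e^{2\pi it}$. It is $1$ on all other edges and on all squares not containing $e$. On the boundary of each of the six squares $Q\supset e$, this function has degree equal to the incidence number $[Q:e]=\pm1$. So we can extend it over $Q$, continuously except at the center, in such a way that $F_e=\theta_Q^{[Q:e]}$ on $Q^\circ$.

Put $V=F_e(y)$ and $V'=F_e(y')$. The matrix $V^*u^*Vu$ is diagonal. Its entry at $\omega$ is $e^{2\pi i\ell}$, where $\ell$ is the signed displacement along $e$ from $y(\omega)$ to $y(u\omega)$. Hence $[u,V]\approx0$ and $\wind(u,V)=\beta_e$. Since $V'$ commutes with $u'\approx u$, we have $\wind(u,V')=0$. So the unitary $G=VV'^*$ almost commutes with $u$, and
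\begin{equation}\label{eqWind}
\wind(u,G)=\beta_e .
\end{equation}

We now localize $G$. Let $\chi=\sum_{Q\supset e}\chi_Q$. Both $1-\chi$ and $(1-\chi)F_e$ are continuous. So $(1-\chi(y))V\approx(1-\chi(y))V'$, and therefore
\[
G-1\approx\sum_{Q\supset e}\chi_Q(y)(G-1).
\]
Write $\theta=\theta_Q(y)$ and $\theta'=\theta_Q(y')$, and define
\[
J_Q^{\nu}=\chi_Q(y)\bigl(\theta^{\nu}\theta'^{\,-\nu}-1\bigr),\qquad \nu=\pm1.
\]
These matrices do not depend on $e$. The matrix $\chi_Q(y)$ commutes with $\theta$, and $\chi_Q(y')\approx\chi_Q(y)$ commutes with $\theta'$. Since $\chi_QF_e=\chi_Q\theta_Q^{[Q:e]}$, it follows that
\[
\chi_Q(y)(G-1)\approx J_Q^{[Q:e]},\qquad J_Q^{-1}\approx\theta^*(J_Q^{+1})^*\theta .
\]
Here the superscript $-1$ on $J_Q$ is the value of $\nu$.

Let $H_Q\subset\ell^2(\Omega)$ be spanned by the $\omega$ with $y(\omega)$ interior to $Q$, and let $\Pi_Q$ be the projection onto it. By the definition of a walk, $u$ commutes with $\Pi_Q$ and with $\theta$. Since $\chi_Q(y)$ almost commutes with $\theta'$, we have $J_Q^\nu\approx\Pi_QJ_Q^\nu\Pi_Q$. Let $v_Q^\nu$ be the compression of $1+J^\nu_Q$ to $H_Q$. We conclude that $G$ is close to the direct sum of the six matrices $v_Q^{[Q:e]}$ and an identity matrix.

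In particular, each $v_Q^{[Q:e]}$ is close to a unitary and almost commutes with $u|_{H_Q}$. Every square has edges of both incidences, so this applies to both values of $\nu$. Define
\[
x_Q=\wind\bigl(u|_{H_Q},v_Q^{+1}\bigr),
\]
with $x_Q=0$ if $H_Q=0$. Then $|x_Q|\le n_Q/2$. The relation between the two matrices $J_Q^{\nu}$ shows that the winding number for $\nu=-1$ is $-x_Q$. So \eqref{eqWind} becomes $\beta_e=\sum_Q[Q:e]\,x_Q$, which is the claim.
\end{proof}

\section{Hardness}

\subsection{Small solutions of linear systems}

An instance of \emph{Label Cover} is a bipartite graph with a map $\pi_{vw}\colon\Sigma\to\Sigma$ for each edge $vw$, where $\Sigma$ is a finite alphabet. A labeling $\ell$ of the vertices satisfies $vw$ if $\pi_{vw}(\ell(v))=\ell(w)$. The PCP theorem \cite{ALMSS} and parallel repetition \cite{Raz} give the following. For every $\eta>0$ there is a $\Sigma$ for which it is NP-hard to distinguish instances where some labeling satisfies all edges from instances where each labeling satisfies less than a fraction $\eta$ of them.

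The next lemma is a variant of the reductions in \cite{ABSS,Dinur}.

\begin{lemma}\label{lemLinear}
For each $\gamma\ge1$ it is NP-hard to distinguish the following cases, given an $m\times N$ matrix $a$ and a vector $b$, both with entries in $\{0,1\}$.
\begin{enumerate}
\item[\rm(Yes)] The system $as=b$ has a solution in $\{0,\pm1\}^N$.
\item[\rm(No)] For no integer $\lambda\ne0$ does $as=\lambda b$ have a solution in $\Z^N$ with $\max_j|s_j|\le\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start from Label Cover with $\eta=\gamma^{-2}$. Let $H$ consist of $|\Sigma|$ columns of a Hadamard matrix, whose order is the least power of two that is at least $|\Sigma|$. For each vertex $v$ introduce vectors of unknowns $s_v\in\Z^\Sigma$ and $t_v$. Impose
\[
\sum_{i\in\Sigma}s_v(i)=1,\qquad t_v=Hs_v,\qquad s_w(j)=\sum_{\pi_{vw}(i)=j}s_v(i).
\]
Move all unknowns to the left-hand sides. Remove the coefficients $-1$ by introducing, for each unknown, a new one and an equation saying that the two add up to $0$.

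A labeling that satisfies every edge gives a solution in which each $s_v$ is a standard basis vector. All unknowns then lie in $\{0,\pm1\}$.

Conversely, take a solution as in (No). Each $s_v$ has sum $\lambda$, so it is nonzero. Its support has at most $\|s_v\|_2^2\le\|Hs_v\|_\infty^2\le\gamma^2$ elements. Label each vertex independently by a uniformly random element of that support. Every $j$ in the support of $s_w$ is the image under $\pi_{vw}$ of some $i$ in the support of $s_v$. So each edge is satisfied with probability at least $\gamma^{-2}$, and some labeling satisfies at least that fraction of the edges.
\end{proof}

\begin{lemma}\label{lemComplex}
From $a$ and $b$ one can construct, in polynomial time, data $\mathcal Y$, $m_Q$, $\beta$ as in Proposition~\ref{propYes}, and squares $Q_1,\dots,Q_N\in\mathcal Y$ of capacity $1$, such that:
\begin{enumerate}[(i)]
\item if $as=b$ has a solution in $\{0,\pm1\}^N$, then $\beta=\partial x$ with $x$ supported in $\mathcal Y$ and $|x_Q|\le m_Q$;
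\item if $\lambda\beta=\partial x$ with $x$ supported in $\mathcal Y$, then $s_j=x_{Q_j}$ solves $as=\lambda b$.
\end{enumerate}
All capacities are at most $N$.
\end{lemma}
\begin{proof}
Write $\R^4=\R^2\times\R^2$. In the first plane consider the squares
\[
R_i=[i-1,i]\times[0,1],\qquad R_i'=[i-1,i]\times[-1,0],\qquad 1\le i\le m,
\]
and the $2$-chains
\[
D_j=\sum_iR_i'+\sum_ia_{ij}R_i,\qquad 1\le j\le N.
\]
The squares of $D_j$ are connected through common edges. In the second plane let $\ell_j$ be the edge path from the origin $o$ straight to $(j,0)$ and then to $(j,1)$.

Let $\mathcal Y$ consist of the squares that occur in the \emph{caps} $D_j\times\{(j,1)\}$, the \emph{walls} $\partial D_j\times\ell_j$, and the \emph{floor} $\sum_iR_i'\times\{o\}$. Squares in caps have capacity $1$, and the others have capacity $N$. Put
\[
Q_j=R_1'\times\{(j,1)\},\qquad \beta=\sum_ib_i\,\partial R_i\times\{o\}.
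\]

The $j$th cap together with the $j$th wall, suitably oriented, has boundary $\partial D_j\times\{o\}$. For (i), add these chains with coefficients $s_j$, and subtract $\sum_js_j$ times the floor. The result has boundary $\beta$ and respects the capacities.

For (ii), an edge shared by two squares of the $j$th cap lies in no other square of $\mathcal Y$, and does not occur in $\beta$. So $x$ is constant on that cap, with value $s_j$. Project $x$ to the first plane, which kills the walls. The image has boundary $\lambda\sum b_i\partial R_i$. The plane has no nonzero $2$-cycles, so the image is $\lambda\sum b_iR_i$. On the other hand, its coefficient at $R_i$ is $\sum_ja_{ij}s_j$.
\end{proof}

\subsection{The proof of Theorem \ref{thmHard} for complex matrices}

Let $c$ be as in Proposition~\ref{propNo}. Given $\delta$, fix $L\ge C\delta^{-1/2}$ with $L^{-2}\le c$, where $C$ is large enough that walks with step $L^{-2}$ have commutators at most $\delta$. Put $\gamma=2L^3$.

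Take an instance of Lemma~\ref{lemLinear}, and apply Lemma~\ref{lemComplex} and Proposition~\ref{propYes}. In polynomial time we obtain a walk, and with it a tuple $X$ over $\Q(i)$.

In the case (Yes), $\dist(X)\le C/L\le C\delta^{1/2}$. Suppose instead that we are in the case (No), and that $\dist(X)\le c$. Proposition~\ref{propNo} gives a chain $x$ with $\partial x=\beta$ and $|x_Q|\le n_Q/2$. This chain is supported in $\mathcal Y$, and $|x_{Q_j}|\le2L^3=\gamma$. By Lemma~\ref{lemComplex}(ii), this contradicts (No).

So the promise problem is NP-hard. As $\delta$ is arbitrary, so is the ratio between the two cases. For $d>5$, append zero matrices. \qed

\subsection{The real and self-dual cases}

We use the following theorem of Loring and S{\o}rensen \cite{LS2}. For each $\e>0$ there is a $\delta>0$ such that any three real symmetric matrices with $\|[S_r,S_s]\|\le\delta$ and $\|\sum S_r^2-1\|\le\delta$ are within $\e$ of three commuting real symmetric matrices.

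The \emph{realification} of a complex self-adjoint tuple $T$ is the same tuple acting on the underlying real space. It is real symmetric, and over $\C$ it is unitarily equivalent to $T\oplus\overline T$.

Let $S_1,S_2,S_3$ be the spin $j$ matrices, of size $k=2j+1\ge3$, normalized so that $\sum S_r^2=1$. Their commutators have norm less than $1/j$. Let $\sigma_r$ be the Pauli matrices. The matrix $\sum S_r\otimes\sigma_r$ has $k+1$ positive and $k-1$ negative eigenvalues, all of modulus at least $1/2$. For $\overline S$ the two counts are interchanged.

\begin{proof}[Proof of Theorem \ref{thmHard} for real and self-dual matrices]
Fix $\e>0$. Choose $k$ so that the realification of $S$ is within $\e$ of a commuting real symmetric triple. Choose $L$ so that $L^{-2}\le c$ and the bound in Proposition~\ref{propYes}(ii) is at most $\e$. Put $\gamma=8kL^3$, and construct $X=X(u,y)$ as before.

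Let $R$ be the realification of the $8$-tuple $(X\otimes1,1\otimes S)$. Then $R$ is real and $R\oplus R$ is self-dual. We have
\[
\dist(R\oplus R)\le\dist_\sharp(R\oplus R)\le\dist_T(R),
\]
where the subscript names the operation $\tau$. So it is enough to bound $\dist_T(R)$ from above in the case (Yes), and $\dist(R\oplus R)$ from below in the case (No). Replacing $S$ by a fixed close rational approximation changes these distances as little as we please.

In the case (Yes), replace $X$ by a commuting tuple within $\e$, and diagonalize it. Then $R$ becomes a direct sum of tuples, each made of five scalars and the realification of $S$. So $\dist_T(R)\le\e$.

In the case (No), write $R\oplus R=(\tilde X,\tilde S)$. Suppose it is within a small $t$ of a commuting tuple $(X',S')$. Let $P$ and $P'$ be the positive spectral projections of $\sum\tilde S_r\otimes\sigma_r$ and $\sum S_r'\otimes\sigma_r$. The spectral gap gives $\|P-P'\|\le Ct$. Suppressing a tensor factor $1_2$, we see that $P$ commutes with $\tilde X$ and $P'$ with $X'$. The matrix $T=PP'+(1-P)(1-P')$ satisfies
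\[
\|T-1\|\le Ct,\qquad TP'=PT,\qquad \|TX_r'-\tilde X_rT\|\le t.
\]
Thus $\|[T,X_r']\|\le Ct$. Expand $(T^*T)^{-1/2}$ in a power series about $1$. We find that the unitary polar factor $W$ of $T$ satisfies $\|[W,X_r']\|\le Ct$, as well as $WP'W^*=P$. So $WX'W^*$ is a commuting tuple that commutes with $P$ and is within $Ct$ of $\tilde X$.

The restriction of $\tilde X$ to the range of $P$ is therefore within $Ct$ of a commuting tuple. This restriction is the direct sum of $2(k+1)$ copies of $X$ and $2(k-1)$ copies of $\overline X$. Now $\overline X=X(u^*,y)$ belongs to the reversed walk, which has flow $-\beta$. So the restriction belongs to a walk with flow $4\beta$. This walk has $n_{Q_j}=16kL^3$, and $n_Q=0$ outside $\mathcal Y$.

If $Ct\le c$, then Proposition~\ref{propNo} and Lemma~\ref{lemComplex}(ii) give an integer solution of $as=4b$ with $|s_j|\le\gamma$. This contradicts (No). Hence $\dist(R\oplus R)$ is at least a positive absolute constant. Since $\e$ was arbitrary, the proof is complete.
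\end{proof}

\end{document}
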